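\documentclass[twocolumn,aps,nofootinbib]{revtex4}
\usepackage{amssymb,amsmath,amsthm,times}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dual}{^\circ}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{An optimal regular position for a convex body and its polar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every $n$-dimensional convex body, symmetric or not, has an
affine image $K$ such that, for every $k$, random sections of $K$ and of
$K\dual$ of codimension $k$ have radius $O(\sqrt{(n/k)\log(en/k)})$. In
the same position, the four covering numbers that compare $K$ and $K\dual$
with the Euclidean ball at scale $t$ are at most $\exp(Cn\log(et)/t^2)$.
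Both rates are optimal. This settles the problem of extending Pisier's
theorem on regular ellipsoids to non-symmetric bodies with no loss in the
exponent. It also gives Milman's quotient of subspace theorem for such
bodies with the bound known in the symmetric case.
\end{abstract}

\maketitle

By a \emph{convex body} we mean a compact convex subset of $\R^n$ that has
an interior point; no symmetry is assumed. A \emph{position} of a body is
its image under an invertible affine map. When the origin is interior to
$K$, the \emph{polar} of $K$ is
$$K\dual=\{y : \langle x,y\rangle\le 1 \mbox{ for all } x\in K\},$$
and we attach to $K$ the symmetric body
$$M=K\cap(-K)\cap K\dual\cap(-K\dual).$$
Its polar $M\dual$ is the convex hull of $\pm K$ and $\pm K\dual$, so both
$K$ and $K\dual$ lie between $M$ and $M\dual$. We write $B$ for the
Euclidean unit ball and $N(A,A')$ for the least number of translates of
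$A'$ that cover $A$. Random subspaces are uniformly distributed, and $C$
stands for an absolute constant that may change from line to line. For
$1\le k\le n$, put
$$\rho_k=510\sqrt{\frac nk\log\frac{en}k}.$$

Our main result is that a single position controls $M\dual$ in every
codimension.

\begin{theorem}\label{main}
Every convex body in $\R^n$ has a position $K$, with the origin in its
interior, such that $M\dual\subseteq\rho_1B$ and the following holds. For
each $1\le k<n$, a random subspace $E$ of codimension $k$ satisfies
$$M\dual\cap E\subseteq\rho_kB$$
with probability at least $1-e^{-k/10}$. If the body is symmetric about
the origin, then $K$ is a linear image of it.
\end{theorem}

The two corollaries below refer to this position.

\begin{corollary}\label{cover}
For every $t\ge1$, each of the numbers
$$N(K,tB),\ \ N(K\dual,tB),\ \ N(B,tK),\ \ N(B,tK\dual)$$
is at most $\exp(Cn\log(et)/t^2)$. The same bound holds for
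$N(M\dual,tB)$ and $N(B,tM)$.
\end{corollary}

\begin{corollary}\label{qs}
For every $1\le k<n/2$, the body $K$ has a projection of a section, of
dimension $n-2k$, whose Banach--Mazur distance from the Euclidean ball is
at most $C(n/k)\log(en/k)$.
\end{corollary}

The factor $\log(et)$ cannot be replaced by any function that is
$o(\log t)$, whatever position is chosen. (Proof: Let $K$ be a position of
the simplex with $N(B,K)\le e^{Cn}$, so that $\Vol K\ge e^{-Cn}\Vol B$.
Let $t=\epsilon\sqrt n$, and suppose that $N=N(K,tB)\le\sqrt n$. Then $K$
has diameter at most $2Nt$, and its vertices are joined by a spanning tree
with fewer than $N$ edges longer than $2t$. Hadamard's inequality gives
$\Vol K\le(2t)^nN^N/n!\le(e^2\epsilon)^n\Vol B$, which is false for a
small constant $\epsilon$. Hence $\log N\ge\epsilon^2n(\log t)/t^2$.) The
proof of Corollary~\ref{cover} then shows that the logarithm in $\rho_k$
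is needed as well.

For symmetric bodies, Pisier \cite{Pisier} proved that for each $\alpha<2$
there is a position, depending on $\alpha$, in which the four covering
numbers are at most $\exp(C_\alpha n/t^\alpha)$. Corollary~\ref{qs} for
symmetric bodies is due to Milman \cite{Milman}. Milman and Pajor
\cite{MP} began the non-symmetric theory, and Klartag and Milman \cite{KM}
proposed a way to extend Pisier's theorem to it. Vritsiou \cite{Vritsiou}
obtained such an extension for $\alpha<2/5$, and left open the problem of
approaching Pisier's exponents. Corollary~\ref{cover} reaches all
$\alpha<2$ in one position. Unlike Vritsiou, we do not prescribe the origin
to be the barycenter or the Santal\'o point.

Two recent papers are closer still. Bizeul \cite{Bizeul} proved the optimal
$MM^*$ estimate for all convex bodies. It bounds the sections of $K$ and
$K\dual$ as in Theorem~\ref{main}, but with $\log n$ in place of
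$\log(en/k)$, so that the bound grows with $n$ when $k$ is proportional to
$n$. Paouris and Pathak \cite{PP} obtained the rate of
Corollary~\ref{cover} for coverings of a body by Euclidean balls, and
pointed out that the logarithm is necessary. What is new here is the
dimension-free bound on sections, and the optimal rate for all four
covering numbers at once and without symmetry.

The proof has some resemblance to Kuperberg's elementary estimate of the
volume product \cite{Kuperberg}. He chooses the inner product in which an
ellipsoid inside $K$ and an ellipsoid inside $K\dual$ become the same. He
then trades $K$ for an intersection of $K$ with $K\dual$, viewed as the
central fiber of a sheared product whose fibers depend concavely on the
base point. Both steps have analogues here, with cones in place of bodies. The inner
product is the Hessian of a self-dual potential, and $M$ comes from a fiber
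of a product of four cones. The concavity of the fibers feeds a maximum
principle, whereas Kuperberg argues by induction.

Two ideas are borrowed. Controlling a Hessian by differentiating a
Monge--Amp\`ere equation twice goes back to Calabi and Pogorelov, and
Klartag \cite{Klartag} used it for convex bodies in high dimension. The
comparison with the heat flow in Lemma~\ref{heat} is modelled on the
martingale comparison of Eldan and Lehec \cite{EL}.

The proof needs some known facts about cones. A \emph{cone} will be a
nonempty open convex cone $\cC\subset\R^d$ whose closure contains no line.
Its dual $\cC^*$ is the interior of
$\{y:\langle x,y\rangle\ge0\mbox{ for all }x\in\cC\}$.

(a) There is a unique smooth function $F$ on $\cC$, the \emph{canonical
potential}, whose Hessian $H=F''$ is a complete Riemannian metric and
satisfies
\begin{equation}\label{ma}
\log\det H=2F.
\end{equation}
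It tends to $+\infty$ at the boundary, and
$F(\lambda x)=F(x)-d\log\lambda$. A linear change of coordinates alters it
only by an additive constant. This is due to Cheng and Yau \cite{CY}; see
\cite[Theorem 1.3]{Fox}.

(b) The metric $H$ has nonpositive Ricci curvature. This is due to Calabi
\cite{Calabi}; see \cite[Theorem 1.5]{Fox}.

(c) The map $x\mapsto-F'(x)$ is a diffeomorphism from $\cC$ onto $\cC^*$.
At the point $-F'(x)$, the canonical potential of $\cC^*$ has value $-F(x)$
and Hessian $H(x)^{-1}$ \cite{Hildebrand}.

Differentiating the homogeneity relation gives, at the point $x$,
\begin{equation}\label{euler}
\langle F',x\rangle=-d,\quad Hx=-F',\quad F'''(x,\cdot,\cdot)=-2H.
\end{equation}
For a function $\phi$ on $\cC$, let $L\phi=\tr(H^{-1}\phi'')$. The symbol
$\preceq$ denotes the usual order on symmetric matrices, and $g$ denotes a
standard Gaussian vector.

\begin{lemma}\label{power}
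For every integer $p\ge1$,
$$L\tr H^p\le6p^2\tr H^p.$$
\end{lemma}

\begin{proof}
Fix a point $x$, and let $\partial_i$ be the derivative along the constant
vector $v_i=H(x)^{-1/2}e_i$. At $x$ we have $L=\sum_i\partial_i^2$ and
$\partial_iH=H^{1/2}S_iH^{1/2}$, where $(S_i)_{ab}=F'''(v_i,v_a,v_b)$ is
symmetric in all three indices. Put $Q=\sum_iS_i^2$, so that
$Q_{ab}=\tr(S_aS_b)$.

In the orthonormal frame $(v_i)$, the Ricci tensor of a Hessian metric is
$\frac14(Q-\sum_i(\tr S_i)S_i)$. By \eqref{ma} we have
$\tr S_i=2\partial_iF$. By \eqref{euler} we have
$\sum_i(\partial_iF)v_i=-x$, and hence $\sum_i(\tr S_i)S_i=4I$. Thus (b)
says that $Q\preceq4I$. Applying $\partial_a\partial_b$ to \eqref{ma} gives
$$\sum_iF''''(v_i,v_i,v_a,v_b)=Q_{ab}+2\delta_{ab},$$
that is,
$$LH=H^{1/2}(Q+2I)H^{1/2}\preceq6H.$$
The product rule now yields
\begin{align*}
L\tr H^p&=p\tr(H^{p-1}LH)\\
&\quad+p\sum_{r=1}^{p-1}\sum_i\tr(H^rS_iH^{p-r}S_i).
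\end{align*}
Diagonalize $H$ and use
$\lambda^r\mu^{p-r}\le\frac rp\lambda^p+\frac{p-r}p\mu^p$. This shows that
$\tr(H^rS_iH^{p-r}S_i)\le\tr(H^pS_i^2)$. Therefore
$$L\tr H^p\le\bigl(6p+4p(p-1)\bigr)\tr H^p\le6p^2\tr H^p.\qedhere$$
\end{proof}

\begin{lemma}\label{heat}
Let $\cC_1,\dots,\cC_m$ be cones in $\R^d$. Suppose that the canonical
potential of $\cC_j$ has Hessian $I$ at a point $a_j\in\cC_j$, and let
$D=\bigcap_j(\overline{\cC_j}-a_j)$. Then for every integer $p\ge1$,
$$\E\dist(g,6\sqrt p\,D)^2\le m\,d\,e^{-p/2}.$$
\end{lemma}

\begin{proof}
Write $F_j$, $H_j$, $L_j$ for the objects attached to $\cC_j$. For
$x=(x_1,\dots,x_m)$ in $\Omega=\cC_1\times\dots\times\cC_m$ and $t\ge0$,
define
$$D_x=\bigcap_j(\overline{\cC_j}-x_j),\qquad
u(t,x)=\E\dist(\sqrt t\,g,D_x)^2.$$
The set $D_x$ is the fiber of $\overline\Omega$ through $x$ in the diagonal
direction. It contains the origin, so $0\le u\le td$. Since
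$D_{(x+x')/2}\supseteq\frac12(D_x+D_{x'})$, the function $u$ is convex in
$x$. It is also continuous in $t$ and locally bounded, so it is jointly
continuous. A diagonal shift of $x$ only translates the fiber:
$$u(t,x_1+h,\dots,x_m+h)=\E\dist(h+\sqrt t\,g,D_x)^2.$$
For $t>0$ the right side is smooth in $(t,h)$ and solves the heat equation.
Let $U$ be its Hessian in $h$ at $h=0$. The function $z\mapsto\dist(z,D_x)^2$
is convex, and it becomes concave when $|z|^2$ is subtracted. Hence
\begin{equation}\label{heateq}
\partial_tu=\tfrac12\tr U,\qquad0\preceq U\preceq2I.
\end{equation}

We compare $u$ with a sum of functions of the separate variables. Let
$$V_j(y)=F_j(y)-F_j(a_j)-\langle F_j'(a_j),y-a_j\rangle.$$
This function is convex, has a strict minimum $0$ at $a_j$, and tends to
$+\infty$ at the boundary. Its sublevel sets are therefore compact subsets
of $\cC_j$. Also $L_jV_j=d$. For $\epsilon>0$, put
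$$W_j=2^{-p}\,t\,e^{6p^2t}\tr H_j^p+\epsilon\bigl(V_j+(d+1)t\bigr).$$
By Lemma~\ref{power},
\begin{equation}\label{super}
\partial_tW_j\ge L_jW_j+2^{-p}\tr H_j^p+\epsilon.
\end{equation}

We claim that $u(t,x)\le\sum_jW_j(t,x_j)$ on $[0,T]\times\Omega$ for every
$T$. The difference $u-\sum_jW_j$ is nonpositive at $t=0$ and negative
outside a compact set. If the claim fails, the difference thus attains its
maximum at a point $(t,x)$ with $t>0$. At this point
\begin{equation}\label{touch}
\partial_tu\ge\sum_j\partial_tW_j,\quad U\preceq\sum_jW_j'',\quad
W_j''\succeq0.
\end{equation}
The second relation comes from varying $x$ diagonally. The third comes from
varying $x_j$ alone, because $u$ is convex in $x_j$.

For each $j$, take the span of the eigenvectors of $H_j(x_j)$ with
eigenvalue at most $2$. Let $P$ be the orthogonal projection onto the
intersection of these $m$ subspaces. Then
$$P\preceq2H_j^{-1}\ \mbox{ for all }j,\qquad
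\tr(I-P)\le\sum_j2^{-p}\tr H_j^p.$$
From \eqref{heateq} and the last two relations in \eqref{touch},
\begin{align*}
\partial_tu&\le\tfrac12\tr(PU)+\tr(I-P)\\
&\le\sum_j\bigl(\tfrac12\tr(PW_j'')+2^{-p}\tr H_j^p\bigr)\\
&\le\sum_j\bigl(L_jW_j+2^{-p}\tr H_j^p\bigr).
\end{align*}
By \eqref{super}, this contradicts the first relation in \eqref{touch}. The
claim follows.

Now take $x_j=a_j$ and $t=1/(36p)$, and let $\epsilon\to0$. We obtain
$$\E\dist(\sqrt t\,g,D)^2\le m\,d\,t\,2^{-p}e^{p/6}\le m\,d\,t\,e^{-p/2}.$$
Dividing by $t$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $K_0$ be the given body, let $d=n+1$, and let $\cC\subset\R^d$ be the
cone over the interior of $K_0\times\{1\}$. Let $a$ be the point of this
slice at which $F$ is least. We use $H(a)$ as the inner product on $\R^d$
from now on, so that $H(a)=I$. By \eqref{euler}, $-F'(a)=a$ and $|a|^2=d$.
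By (c), the same point $a$ lies in $\cC^*$, and the canonical potential of
$\cC^*$ also has Hessian $I$ there.

Since $a$ minimizes $F$ on the slice, the slice is parallel to $a^\perp$.
Identify $a^\perp$ isometrically with $\R^n$, and define
$$K=\{y\in a^\perp:a+\sqrt d\,y\in\overline\cC\}.$$
This is a position of $K_0$ with the origin in its interior. If $K_0=-K_0$,
then the uniqueness of $F$ forces $a=(0,1)$, and $K$ is a linear image of
$K_0$. For $y,y'\in a^\perp$ we have
$$\langle a+\sqrt d\,y,a+\sqrt d\,y'\rangle=d(1+\langle y,y'\rangle),$$
and therefore
$$-K\dual=\{y\in a^\perp:a+\sqrt d\,y\in\overline{\cC^*}\}.$$

Apply Lemma~\ref{heat} to the four cones $\pm\cC$ and $\pm\cC^*$, with the
points $\pm a$. The set $D$ consists of the vectors $z$ for which both
$a+z$ and $a-z$ lie in $\overline\cC\cap\overline{\cC^*}$. Write such a
vector as $z=\tau a+y$ with $y\in a^\perp$. As $\langle a\pm z,a\rangle\ge0$,
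we have $|\tau|\le1$. Hence
$$\pm y\in(1\pm\tau)\sqrt d\,\bigl(K\cap(-K\dual)\bigr)
\subseteq2\sqrt d\,\bigl(K\cap(-K\dual)\bigr).$$
So the orthogonal projection of $D$ onto $a^\perp$ lies in $2\sqrt d\,M$.
Projection does not increase distances. For a standard Gaussian vector $g$
in $\R^n$, we conclude that
\begin{equation}\label{key}
\E\dist(g,12\sqrt{pd}\,M)\le2\sqrt d\,e^{-p/4}.
\end{equation}

Given $k$, let $p$ be the least integer with $p\ge2\log(256d/k)$. The right
side of \eqref{key} is then at most $\sqrt k/8$. Since $d\le2n$, we have
$p\le14\log(en/k)$, and so $12\sqrt{pd}\le\rho_k\sqrt k/8$. If $\delta$
denotes the distance in \eqref{key}, then $\E\delta\le\sqrt k/8$ and
\begin{equation}\label{pair}
|\langle g,y\rangle|\le\frac{\rho_k\sqrt k}8+\delta|y|
\qquad\mbox{for all }y\in M\dual.
\end{equation}
Take $k=1$ and average over $g$. This gives
$\sqrt{2/\pi}\,|y|\le(\rho_1+|y|)/8$, and hence $M\dual\subseteq\rho_1B$.

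For general $k$, let $\Theta$ be the set of unit vectors $\theta$ with
$\rho_k\theta\in M\dual$. We may assume that $\Theta$ is nonempty. By
\eqref{pair}, its Gaussian width
$w=\E\max_{\theta\in\Theta}\langle g,\theta\rangle$ is at most $\sqrt k/4$.
Let $\Gamma$ be a $k\times n$ standard Gaussian matrix. Gordon's inequality
\cite{Gordon} implies that
$$\E\min_{\theta\in\Theta}|\Gamma\theta|\ge\sqrt{k/2}-w.$$
The minimum is a $1$-Lipschitz function of $\Gamma$. By Gaussian
concentration, it vanishes with probability at most
$$\exp\bigl(-\tfrac12(\sqrt{k/2}-\sqrt k/4)^2\bigr)\le e^{-k/10}.$$
The kernel $E$ of $\Gamma$ is a random subspace of codimension $k$. When it
misses $\Theta$, convexity gives $M\dual\cap E\subseteq\rho_kB$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cover}]
It suffices to treat $N(M\dual,tB)$ and $N(B,tM)$. Let $c_j$ be the least
radius of a section of $M\dual$ by a subspace of codimension less than $j$.
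These are the Gelfand numbers of the identity map from the normed space
with unit ball $M\dual$ to $\ell_2^n$, and the Kolmogorov numbers of its
adjoint. Carl's inequality \cite{Carl}, applied to these two maps, says
that both covering numbers are at most $2^{k-1}$ whenever
$$t\ge\frac Ck\max_{j\le k}jc_j.$$
By the theorem, $c_1\le\rho_1$ and $c_j\le\rho_{j-1}$ for $2\le j\le n$.
The sequence $j\rho_j$ is increasing, so the maximum is at most $2k\rho_k$.
Thus there is an absolute constant $C_0$ such that both covering numbers
are at most $2^{k-1}$ when $t\ge C_0\rho_k$.

If $t\ge C_0\rho_n$, take the least $k$ with $t\ge C_0\rho_k$. Then either
$k=1$ or $t<C_0\rho_{k-1}$, and in both cases $k-1\le Cn\log(et)/t^2$.
Since $\rho_n=510$, the remaining values of $t$ are bounded. For these we
use the fact that a symmetric convex body is covered by $(1+2\lambda)^n$
translates of its dilate by $1/\lambda$.
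\end{proof}

\begin{proof}[Proof of Corollary~\ref{qs}]
For $k\le6$ the claim follows from
$\rho_1^{-1}B\subseteq K\subseteq\rho_1B$. Let $k\ge7$, and choose a random
pair $Y,Z$ of mutually orthogonal $k$-dimensional subspaces. With
probability at least $1-2e^{-k/10}>0$, both $Y^\perp$ and $Z^\perp$ satisfy
the conclusion of the theorem. Fix such a pair, and let $P$ be the
orthogonal projection onto $(Y+Z)^\perp$. Then
$P(K\cap Y^\perp)\subseteq\rho_kPB$.

By polarity, the orthogonal projection of $M$ onto $Z^\perp$ contains
$\rho_k^{-1}B\cap Z^\perp$. So each $x\in\rho_k^{-1}PB$ has a lift
$x+z\in M$ with $z\in Z$. This lift lies in $K\cap Y^\perp$, and $P$ maps
it to $x$. Hence
$$\rho_k^{-1}PB\subseteq P(K\cap Y^\perp)\subseteq\rho_kPB,$$
and the distance from the ball is at most $\rho_k^2$.
\end{proof}

\end{document}
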